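\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\whp}{{\bf whp}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ov}{{\rm ov}}
\newcommand{\ind}{{\rm in}}
\newcommand{\outd}{{\rm out}}
\newcommand{\eps}{\varepsilon}

\title{Graph alignment in preferential attachment models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the alignment, or de-anonymization, of affine preferential attachment (PA) graphs. Two graphs are sampled from one PA graph on $n$ vertices by retaining its edges independently with probabilities $s_A$ and $s_B$, and all vertex labels are erased. The task is to recover the correspondence between the two vertex sets, without being told any part of it.

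We prove that a positive fraction of the correspondence can be recovered if and only if $s_As_B\nu>1$. Here $\nu$ is an explicit constant when the power-law exponent $\tau$ exceeds $3$, and $\nu=\infty$ when $\tau\in(2,3]$. Above the threshold, an algorithm with running time $n^{1+\eta}$ matches a positive fraction of the vertices and makes no error. At the threshold and below it, no procedure matches more than $o(n)$ vertices correctly. We also bound the recoverable fraction from both sides in terms of the local limit.

In particular, two samples of the Barab\'asi--Albert graph can be partially aligned however small the retention probabilities are. The gap between possible and efficient alignment that is expected for Erd\H{o}s--R\'enyi graphs does not occur in these models.
\end{abstract}

\section{Introduction}

Data on a social network are often released with the names removed. Narayanan and Shmatikov \cite{NS} showed experimentally that many names can be restored by comparing the released graph with a second network on the same people. Pedarsani and Grossglauser \cite{PG} proposed a model for this situation, in which both networks are random subgraphs of a hidden parent graph. The resulting \emph{graph alignment} problem raises two questions. When do the two graphs determine a positive fraction of the correspondence? When can such a fraction be computed efficiently?

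Most of the theory concerns an Erd\H{o}s--R\'enyi parent. The networks that motivate the problem, however, are sparse and have power-law degrees, and the standard model for them is preferential attachment \cite{BA}. For a PA parent, the best guarantee we know is due to Korula and Lattanzi \cite{KL}. It assumes that a constant fraction of the correct pairs, called \emph{seeds}, is given in advance, and that the mean degree is large. To our knowledge, both questions have been open for PA graphs. We answer them here without seeds, by adapting the degree layers and path counts with which Dommers, van der Hofstad and Hooghiemstra \cite{DHH} bounded the diameter of these graphs.

We start with the model. Fix an integer $m\ge2$, a real number $\delta>-m$ and $s_A,s_B\in(0,1]$, and write $[n]=\{1,\dots,n\}$.

\begin{itemize}
\item[(a)] \emph{The parent graph.} The multigraph $G_2$ consists of $m$ edges from vertex $2$ to vertex $1$. Each vertex $z\ge3$ arrives with $m$ edges, which it attaches one after the other. Each edge chooses $u\in[z-1]$ with probability proportional to $\delta$ plus the current degree of $u$. We write $G=G_n$ for the graph on $[n]$. This is the sequential PA model of \cite{BBCS}, called model (d) in \cite{Hof}. Its degrees have power-law exponent $\tau=3+\delta/m$, and $\delta=0$ is the Barab\'asi--Albert case.

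\item[(b)] \emph{The two samples.} Each edge of $G$ is put in $A$ with probability $s_A$, and in $B$ with probability $s_B$, all choices being independent. The edges that are put in both form the \emph{intersection graph} $H$. Thus $H$ retains each edge of $G$ with probability
\[
p=s_As_B .
\]

\item[(c)] \emph{The task.} The vertices of $A$ and $B$ are relabelled by independent uniform permutations $\pi_A$ and $\pi_B$. An \emph{estimator} knows the parameters and sees the two relabelled, undirected multigraphs. It outputs a partial map from the vertices of the first to those of the second. A pair in the output is \emph{correct} when it equals $(\pi_A(v),\pi_B(v))$ for some $v$. The \emph{overlap} $\ov$ is the number of correct pairs.
\end{itemize}

\subsection{The threshold for alignment in preferential attachment models}

Define
\begin{equation}\label{nu}
\nu=\frac2\delta\Big(m(m+\delta)+\sqrt{m(m-1)(m+\delta)(m+\delta+1)}\Big)\quad\text{for }\delta>0,
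\qquad \nu=\infty\quad\text{for }\delta\le0 .
\end{equation}
The abbreviation \whp\ means ``with probability tending to one as $n\to\infty$''.

\begin{theorem}[No alignment for $p\nu\le1$]\label{thm-below}
Fix $m\ge2$ and $\delta>0$, and assume that $p\nu\le1$. Then every estimator has $\EE[\ov]=o(n)$. This remains true if the estimator is also given the arrival times of the vertices of $A$.
\end{theorem}

\begin{theorem}[Efficient alignment for $p\nu>1$]\label{thm-above}
Fix $m\ge2$ and $\delta>-m$, and assume that $p\nu>1$. Then there is an $\eps>0$ with the following property. For every $\eta>0$ there is an algorithm that, \whp, runs in time $O(n^{1+\eta})$ and outputs at least $\eps n$ pairs, all of which are correct.
\end{theorem}

Together, Theorems \ref{thm-below} and \ref{thm-above} cover all values of the parameters, including the critical one. For $\tau\in(2,3]$, the condition $p\nu>1$ always holds.

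We next ask how much can be recovered. Seen from a uniform vertex, $G_n$ converges locally in distribution to a locally finite random rooted tree, the P\'olya point tree; see \cite{BBCS}, and \cite{GHHR,Hof} for all $\delta>-m$. Retain each edge of this tree independently with probability $p$. Let $\zeta_i$ be the probability that the root then starts $i$ infinite paths that have only the root in common.

\begin{theorem}[The size of the overlap]\label{thm-size}
Fix $m\ge2$ and $\delta>-m$.
\begin{itemize}
\item[(i)] Every estimator satisfies $\limsup_n\EE[\ov]/n\le\zeta_1$.
\item[(ii)] Assume that $p\nu>1$. For every $\eta>0$ there is an algorithm that runs in time $O(n^{1+\eta})$ \whp, outputs $o(n)$ incorrect pairs in expectation, and satisfies $\liminf_n\EE[\ov]/n\ge\zeta_2-\eta$.
\end{itemize}
\end{theorem}

The edges that lead from the root to successively older vertices form an $m$-ary tree. Comparison with a branching process with ${\rm Bin}(m,p)$ offspring therefore shows that $\zeta_2\to1$ as $mp\to\infty$. For fixed parameters, we do not close the gap between $\zeta_2$ and $\zeta_1$. We expect the following.

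\begin{conjecture}[Convergence of the optimal overlap]
For $p\nu>1$, the largest possible value of $\EE[\ov]/n$ converges, and polynomial-time algorithms come arbitrarily close to the limit.
\end{conjecture}

\subsection{Discussion of related models and of the method}

Consider first an Erd\H{o}s--R\'enyi parent with constant mean degree $d$, and $s_A=s_B=s$. A positive fraction cannot be recovered when $ds^2\le1$ \cite{GLM}, and can be recovered, by an inefficient procedure, when $ds^2>1$ \cite{DD}. Polynomial-time algorithms are known when $d$ is large and $s^2$ exceeds Otter's constant $0.338\ldots$ \cite{GMS,MWXY}, and there is evidence that this barrier is real \cite{DDL}. Our threshold is the analogue of $ds^2=1$, since $1/\nu$ is the critical probability for percolation on PA graphs, as shown by Hazra, van der Hofstad and Ray \cite{HHR}. The new feature is that a fast algorithm reaches it.

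For Chung--Lu graphs with $\tau\in(2,3)$, Bringmann, Friedrich and Krohmer \cite{BFK} match polynomially many vertices of high degree without seeds. Chiasserini, Garetto and Leonardi \cite{CGL}, and Yu, Xu and Lin \cite{YXL}, match a large part of such graphs from few seeds. Theorem \ref{thm-size}(ii) shows that, in our version of the PA model, the nearly complete recovery for large $mp$ found in \cite{KL} needs no seeds.

Two ideas from \cite{DHH} guide the proofs. The first is to bound the probability of a path by a product of explicit factors, following \cite{BR}, and to sum these products against a power of the vertex label. With the sharp constants, which were also used for distances in \cite{HZ}, this produces $\nu$. The second is to start from an inner core and move outwards through layers defined by degree. Each layer is tied to the previous one by \emph{connectors}, which are vertices that arrive later. In \cite{DHH}, the layers transmit a bound on the distance to the core. Here they transmit the identity of the vertices. We let the degrees drop only by a constant factor per layer, and we replace connectors by paths of bounded length. Because the PA graph looks alike at all scales of time, every step then starts from a \emph{positive density} of known vertices. This is why a local rule works all the way down to the threshold. An Erd\H{o}s--R\'enyi graph offers no such sequence of scales.

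Several other ingredients have precedents. Vertices are processed in order of decreasing degree in \cite{KL,CGL,YXL}, and the largest degrees provide the starting point in \cite{BFK}. Disjoint paths to known vertices serve as certificates in the work of Mossel and Xu \cite{MX}. Automorphisms of the intersection graph are used to prove impossibility in \cite{CK,GLM}.

\medskip
Section \ref{sec-below} contains the path counts and the proof of Theorem \ref{thm-below}. Theorems \ref{thm-above} and \ref{thm-size} are proved in Sections \ref{sec-above} and \ref{sec-size}. Two technical lemmas are proved in the appendix.

\section{No alignment for $p\nu\le1$: Proof of Theorem \ref{thm-below}}\label{sec-below}

Throughout the paper,
\[
\alpha=m+\delta,\qquad \lambda=2m+\delta,\qquad a=\frac m\lambda,\qquad
\kappa(u,z)=\frac1{(u\wedge z)^{a}(u\vee z)^{1-a}} .
\]
Note that $1-a=\alpha/\lambda$, and that $a<1/2$ precisely when $\delta>0$. We direct each edge of $G$ from its younger to its older end, and call the $m$ edges leaving $z$ the \emph{slots} of $z$.

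We use the P\'olya representation of $G$; see \cite{BBCS} and \cite[Chapter 5]{Hof}. Let $\psi_1=1$, and let $\psi_u$, $u\ge2$, be independent, with
\[
\psi_u\sim{\rm Beta}(\alpha,\beta_u),\qquad \beta_u=(2u-3)m+(u-1)\delta .
\]
Given $\psi=(\psi_u)_{u\le n}$, let all slots choose their targets independently, where a slot of $z$ chooses $u<z$ with probability
\begin{equation}\label{q}
q(u,z)=q(z,u)=\psi_u\prod_{u<i<z}(1-\psi_i).
\end{equation}
The resulting graph has the law of $G$.

Let $\Gamma=(z_0,\dots,z_k)$, $k\ge1$, be a \emph{path}, by which we mean a sequence of distinct vertices. Let $\ind(u)$ and $\outd(u)$ count the younger and the older neighbours of $u$ along $\Gamma$. With $\alpha^{(i)}$ the rising and $(m)_i$ the falling factorial, the \emph{weight} of $\Gamma$ is
\begin{equation}\label{w}
w(\Gamma)=\prod_{u\in\Gamma}\alpha^{(\ind(u))}(m)_{\outd(u)}\ \prod_{i=1}^k\frac{\kappa(z_{i-1},z_i)}{\lambda}.
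\end{equation}
Let $X_\Gamma$ be the number of copies of $\Gamma$ in $G$, that is, the product of the multiplicities of its edges. The next lemma is a sharp form of \cite[Corollary 2.3]{DHH} for our model.

\begin{lemma}[Path probabilities]\label{lem-path}
For fixed $k$, and uniformly in paths $\Gamma$ of length $k$,
\[
\EE[X_\Gamma]=w(\Gamma)\exp\big(O(1/\min\Gamma)\big).
\]
\end{lemma}

\begin{proof}
The slots can be chosen in $\prod_u(m)_{\outd(u)}$ ways. By \eqref{q}, each choice has probability $\prod_u\EE[\psi_u^{\ind(u)}(1-\psi_u)^{r(u)}]$. Here $r(u)\le k$ counts the edges of $\Gamma$ with one end below $u$ and the other above $u$, and $\ind(u)=0$ for $u\notin\Gamma$. Since $\alpha+\beta_u=\lambda u-2m$, for $u\ge2$,
\[
\EE[\psi_u^i(1-\psi_u)^r]=\frac{\alpha^{(i)}\beta_u^{(r)}}{(\alpha+\beta_u)^{(i+r)}}
=\frac{\alpha^{(i)}}{(\lambda u)^i}\exp\Big(-\frac{(1-a)r}{u}+O\Big(\frac iu+\frac1{u^2}\Big)\Big).
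\]
The last expression is also valid for $u=1$, where $r=0$. We multiply over $u\ge\min\Gamma$. Apart from the rising factorials and the errors, an edge with ends $u<z$ contributes
\[
\frac1{\lambda u}\exp\Big(-(1-a)\sum_{u<i<z}\frac1i\Big)=\frac{\kappa(u,z)}\lambda\, e^{O(1/u)} . \qedhere
\]
\end{proof}

Formula \eqref{w} also makes sense for distinct positive real numbers. For $0\le\epsilon<1$, let $I_k(\epsilon)$ be the integral of $w$ over $(\epsilon,1]^{k+1}$. As $\kappa$ is homogeneous of degree $-1$, convergence of Riemann sums gives, for fixed $k$ and $\epsilon>0$,
\begin{equation}\label{riemann}
\sum_{\Gamma\subset(\epsilon t,t]}w(\Gamma)=(I_k(\epsilon)+o(1))\,t\qquad\text{as }t\to\infty,
\end{equation}
where the sum is over the paths of length $k$. The constant $\nu$ enters through the following lemma, which is proved in Section \ref{app-growth}.

\begin{lemma}[The growth rate of path weights]\label{lem-growth}
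\begin{itemize}
\item[(i)] If $\delta>0$, then $I_k(0)\le C\nu^k/\sqrt k$ for some constant $C$ and all $k\ge1$.
\item[(ii)] For all $\delta>-m$ and $0<\nu'<\nu$, there is an $\epsilon>0$ such that $\sup_kI_k(\epsilon)/(\nu')^k=\infty$.
\end{itemize}
\end{lemma}

The proof of Theorem \ref{thm-below} has two steps. We show that almost all vertices lie in small components of $H$, and then that such vertices cannot be matched.

\subsection{The components of the intersection graph}

Let $N_{>L}$ be the number of vertices whose component in $H$ has more than $L$ vertices.

\begin{proposition}[Components are small]\label{prop-small}
If $\delta>0$ and $p\nu\le1$, then
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\EE[N_{>L}]/n=0 .
\]
\end{proposition}

\begin{proof}
Fix $b\in(a,1/2)$. As in \cite[Lemma 2.4]{DHH}, comparison with integrals gives
\[
\sum_{z'\ne z}\kappa(z,z')(z')^{-b}\le\Big(\frac1{b-a}+\frac1{1-a-b}\Big)z^{-b}.
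\]
We iterate this bound and use that $(n/z')^b\ge1$ on $[n]$. It follows that the paths of length $i$ starting at $z$ have total weight at most $C^i(n/z)^b$. Hence, for fixed $k$, the paths of length $k$ that visit $[1,\epsilon n]$ have total weight at most
\[
C_k\sum_{z\le\epsilon n}(n/z)^{2b}\le C_k'\epsilon^{1-2b}n .
\]
Let $P_k$ be the number of paths of length $k$ in $H$, counted with multiplicity, so that $P_0=n$. We apply Lemma \ref{lem-path}, use \eqref{riemann} for the paths inside $(\epsilon n,n]$, and let $\epsilon\downarrow0$. By Lemma \ref{lem-growth}(i),
\[
\limsup_n\EE[P_k]/n\le p^kI_k(0)\le C/\sqrt k\qquad(k\ge1).
\]
If a vertex starts no path of length $k$, then the size of its component is at most the number of shorter paths that it starts. Thus $N_{>L}\le P_k+L^{-1}\sum_{i<k}P_i$. Let $n$, $L$ and $k$ tend to infinity, in this order.
\end{proof}

\subsection{Small components cannot be matched}

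\begin{proposition}[An upper bound on the overlap]\label{prop-sym}
Fix $\delta>-m$ and $L\ge1$. Every estimator, even one that knows $\pi_A$, satisfies $\EE[\ov]\le\EE[N_{>L}]+o(n)$.
\end{proposition}

\begin{proof}
We may take $\pi_A$ to be the identity and the estimator $\hat\pi$ to be deterministic. Let $\omega$ denote the multigraph $G$ in which each edge is marked by the samples that contain it. Let $F$ consist of the edges that are in $B$ but not in $A$.

Fix an integer $N$, and put $v$ in the \emph{bin} $\lceil Nv/n\rceil$. Call $v$ \emph{clean} if no edge of $F$ joins it to its own bin. The \emph{colour} of $v$ records its bin, its in-degree and out-degree in $F$, and whether it is clean. Let $\mathfrak S(\omega)$ be the group of automorphisms of the undirected multigraph $H$ that preserve colours and fix every vertex that is not clean. For $g\in\mathfrak S(\omega)$, we obtain $g\omega$ by replacing each edge $z\to u$ of $F$ by $g(z)\to g(u)$. All other edges stay in place.

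An edge of $F$ inside a bin is not moved. Any other edge of $F$ is moved to an edge between the same two bins, so it still points from the younger to the older end. Every vertex keeps its in-degree, its out-degree and its colour. Therefore $g\omega$ is again a possible marked graph, and $\mathfrak S(g\omega)=\mathfrak S(\omega)$.

Moreover, $\PP(g\omega)=\PP(\omega)$. Indeed, the denominators in the growth rule are deterministic, so the probability of a given assignment of targets to all slots depends only on the in-degrees. The number of edges with each mark is unchanged. Finally, the number of assignments of targets and marks that produce $\omega$ is $(m!)^{n-1}$ divided by the factorials of the multiplicities of the marked edges, and $g$ only permutes these multiplicities.

The sample $A$ is the same in $\omega$ and $g\omega$, while $B$ becomes $g(B)$. Fix a class $\mathcal O=\{g\omega:g\in\mathfrak S(\omega)\}$, and write $\mathfrak S$ for its group. For $g\in\mathfrak S$, the map $(\omega,\pi_B)\mapsto(g\omega,\pi_B\circ g^{-1})$ is a probability-preserving bijection on the event $\{\omega\in\mathcal O\}$. It does not change the input of the estimator. Hence
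\[
\PP\big(\hat\pi(v)=\pi_B(v)\mid\mathcal O\big)=\PP\big(\hat\pi(v)=\pi_B(g^{-1}(v))\mid\mathcal O\big).
\]
Averaging over $g$ bounds the left side by one over the size of the orbit of $v$. Summing over $v$, we see that $\EE[\ov]$ is at most the expected number of orbits of $\mathfrak S(\omega)$ on $[n]$.

Call $v$ \emph{tame} if its component in $H$ has at most $L$ vertices, all of which are clean and have degree at most $N$ in $G$. Two tame vertices with isomorphic rooted coloured components lie in the same orbit. So the tame vertices form at most $C(L,N)$ orbits. At most $2mn/N$ vertices have degree above $N$. By Lemma \ref{lem-path}, the expected number of edges inside bins is at most
\[
C\sum_{z\le n}\ \sum_{0<z-u<n/N}\kappa(u,z)\le C'(n/N)^{1-a}\sum_{z\le n}z^{a-1}\le C''nN^{a-1}.
\]
Each vertex that is not clean or has large degree affects at most $L$ vertices in components of size at most $L$. Consequently,
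\[
\EE[\ov]\le C(L,N)+\EE[N_{>L}]+Ln\big(2m/N+2C''N^{a-1}\big).
\]
Since $N$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-below}]
Combine Propositions \ref{prop-small} and \ref{prop-sym}.
\end{proof}

\section{Efficient alignment for $p\nu>1$: Proof of Theorem \ref{thm-above}}\label{sec-above}

We first fix the constants. Let $\xi_u=\lambda u\psi_u$. As $u\to\infty$, this variable converges in distribution to a Gamma variable with shape $\alpha$, whose $i$th moment is $\alpha^{(i)}$. Choose $\nu'<\nu$ and $\vartheta\in(3/4,1)$ with $p\vartheta\nu'>1$. By Lemma \ref{lem-growth}(ii), there is a $K\ge2$ such that
\begin{equation}\label{K}
\sup_k\,(p\vartheta)^kI_k(1/K)=\infty .
\end{equation}
Choose $M$ such that, for all large $u$,
\begin{equation}\label{M}
\EE\big[\xi_u^i;\ 1/M\le\xi_u\le M\big]\ge\vartheta\alpha^{(i)},\qquad i=0,1,2.
\end{equation}
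An integer $\ell\ge1$ will be chosen in Proposition \ref{prop-step}, and after that a small $\gamma>0$. Put $\chi=a/100$ and
\[
t_j=nK^{j-J},\qquad d_j=(n/t_j)^a,\qquad 0\le j\le J,
\]
where $J=O(\log n)$ is the largest integer for which $t_0\ge n^\chi$.

A \emph{spider} consists of five paths of length $\ell+1$, its \emph{legs}, that start at a common \emph{centre} and are otherwise disjoint. The other ends of the legs are its \emph{feet}. We write $D^A_x$ and $D^B_x$ for the degrees in $A$ and $B$. The algorithm has the following stages.

\begin{description}
\item[Stage $0$.] Match $x$ in $A$ to $x'$ in $B$ if $D_x^A\ge n^{a(1-2\chi)}$ and
\[
\big|D^B_{x'}/s_B-D^A_x/s_A\big|\le n^{-a/4}D_x^A/s_A .
\]
\item[Stage $j=1,\dots,J$.] Let $A_j$ be the subgraph of $A$ induced by the vertices $x$ with
\[
n^{-\gamma}d_j\le1+D_x^A\le n^\gamma d_j ,
\]
and define $B_j$ in the same way. Match $x$ to $x'$ if they are the centres of spiders in $A_j$ and $B_j$, respectively, whose feet were matched to each other in earlier stages.
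\end{description}
If a vertex is ever matched in two different ways, the algorithm gives up. It makes no use of the labels, so in the analysis we give all vertices their true labels. A pair is then correct when $x=x'$.

The proof consists of three steps. Proposition \ref{prop-core} treats Stage $0$, Proposition \ref{prop-noerror} excludes errors in the later stages, and Proposition \ref{prop-step} shows that each stage matches many vertices. The vertices that we follow are those in the \emph{layers}
\[
Q_j=\{u\in(t_j/K,t_j]:\ 1/M\le\xi_u\le M\},\qquad 0\le j\le J .
\]
We also write
\[
y_u=\xi_u(n/u)^a,\qquad \Pi_u=\prod_{u<i\le n}(1-\psi_i),\qquad \mu_u=m1_{\{u\ge2\}}+m\sum_{z>u}q(u,z).
\]
Thus $\mu_u$ is the conditional mean of the degree of $u$ in $G$. The next lemma is proved in Section \ref{app-weights}.

\begin{lemma}[Weights and degrees]\label{lem-weights}
There is a $C$ such that $\PP(\xi_z\le x)\le Cx^\alpha$ for all $z\ge2$ and $x>0$. Further, the following hold \whp, uniformly in $1\le u<z\le n$.
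\begin{itemize}
\item[(i)] $\max_{v}\xi_v\le\log^2n$, $\ \Pi_u=n^{o(1)}(u/n)^{1-a}$ and $q(u,z)=n^{o(1)}\xi_u\kappa(u,z)$. For $u\ge\log n$, moreover, $q(u,z)=(1+o(1))\xi_u\kappa(u,z)/\lambda$.
\item[(ii)] For all $v\in[n]$, $|D_v^A-s_A\mu_v|\le\sqrt{\mu_v}\log n+\log^2n$. Both $1+\mu_v$ and $1+D_v^A$ equal $n^{o(1)}(1+y_v)$. The same holds for $B$.
\end{itemize}
\end{lemma}

The event in (i) depends only on $\psi$. By (ii), \whp,
\begin{equation}\label{inside}
Q_{j-1}\cup Q_j\ \text{ is contained in the vertex sets of both $A_j$ and $B_j$},\qquad 1\le j\le J .
\end{equation}

\subsection{Matching the inner core}

\begin{proposition}[The inner core is matched by its degrees]\label{prop-core}
With high probability, Stage $0$ produces only correct pairs and matches every vertex of $Q_0$.
\end{proposition}

\begin{proof}
We work on the events of Lemma \ref{lem-weights}. Call $u$ \emph{large} if $y_u\ge n^{a(1-5\chi/2)}$. A large vertex has $u\le n^{3\chi}$ and $\mu_u\ge n^{a(1-3\chi)}$. Every vertex with $D^A_u\ge n^{a(1-2\chi)}$ is large, and so is every vertex of $B$ to which it can be matched.

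Put $\Sigma=\sum_{z=2}^n1/\Pi_{z-1}=n^{1+o(1)}$. For large $u$, the terms with $z\le u$ contribute at most $n^{1-a(1-3\chi)+o(1)}$ to $\Sigma$. Since $q(u,z)=\psi_u\Pi_u/\Pi_{z-1}$, Lemma \ref{lem-weights}(ii) shows that, for all large $u$,
\begin{equation}\label{degree}
\text{both }\ D_u^A/s_A\ \text{ and }\ D_u^B/s_B\ \text{ equal }\ m\Sigma\,\psi_u\Pi_u\big(1+O(n^{-a/3})\big).
\end{equation}
Hence every vertex with $D^A_u\ge n^{a(1-2\chi)}$ is matched to itself. This includes $Q_0$, where the degrees are $n^{a(1-\chi)+o(1)}$.

By \eqref{degree}, an incorrect pair requires $v<u\le n^{3\chi}$ for which the logarithm of
\[
\frac{\psi_u\Pi_u}{\psi_v\Pi_v}=\frac{\psi_u}{1-\psi_u}\cdot\frac1{\psi_v\prod_{v<i<u}(1-\psi_i)}
\]
is at most $2n^{-a/4}$ in absolute value. The two factors on the right are independent. The first is distributed as a Gamma variable with shape $\alpha$ divided by an independent variable. Its logarithm therefore has a density bounded by a constant that depends only on $\alpha$. So the probability that such $u,v$ exist is $O(n^{6\chi-a/4})=o(1)$.
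\end{proof}

\subsection{The later stages make no errors}

The degree of a vertex does not determine its age. In particular, $A_j$ may contain very old vertices whose weight happens to be small. The next lemma shows that they do no harm. Let
\[
V_j=\{u\in[n]:\ n^{-2\gamma}d_j\le1+y_u\le n^{2\gamma}d_j\}.
\]
This set depends only on $\psi$. By Lemma \ref{lem-weights}(ii), \whp\ it contains all vertices of $A_j$ and $B_j$, for every $j$.

\begin{lemma}[Graphs of comparable degrees are sparse]\label{lem-sparse}
There is a $C=C(m,\delta)$ such that, for fixed $\ell$ and sufficiently small $\gamma>0$, the following holds \whp\ for all $1\le j\le J$. The induced graph $G[V_j]$ has maximal degree at most $n^{C\gamma}$, and none of its subgraphs on at most $10\ell+12$ vertices has more edges than vertices.
\end{lemma}

\begin{proof}
Write $t=t_j$ and $r_z=t^{-1}(t/z)^{1-a}$. The constant $C$ may grow from line to line. On the event in Lemma \ref{lem-weights}(i), the upper bound on $y_u$ gives
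\begin{equation}\label{qr}
q(u,z)\le n^{3\gamma}r_z\qquad\text{for }u\in V_j,\ z>u .
\end{equation}
On the same event, $1+y_z\le(1+\log^2n)(n/z)^a$, so that all $z\in V_j$ satisfy $z\le Z:=n^{3\gamma/a}t$. For $z\ge2$, the identity $a\alpha=m(1-a)$ yields
\[
\PP(z\in V_j)\le\PP\big(\xi_z\le n^{2\gamma}(z/t)^a\big)\le Cn^{2\gamma\alpha}(z/t)^{m(1-a)} .
\]
Therefore, for $0\le i\le m$,
\[
\EE\Big[\sum_{z\in V_j,\ 2\le z\le Z}r_z^i\Big]\le Cn^{2\gamma\alpha}t^{-i}\sum_{z\le Z}(z/t)^{(m-i)(1-a)}\le n^{C\gamma}t^{1-i}.
\]
By Markov's inequality and a union bound, \whp,
\begin{equation}\label{rsum}
\sum_{z\in V_j,\ z\ge2}r_z^i\le n^{C\gamma}t^{1-i}\qquad\text{for all }j\text{ and }0\le i\le m .
\end{equation}
For $i=0$ we may include $z=1$ in the sum. This is the only case in which vertex $1$ is needed below, because it has no slots.

Now condition on $\psi$. Consider a directed multigraph with $k$ vertices, $k+1$ edges and out-degrees $i_1,\dots,i_k$. It can only occur in $G$ if all out-degrees are at most $m$. By \eqref{qr} and \eqref{rsum}, its expected number of copies in $G[V_j]$ is at most
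\[
(mn^{3\gamma})^{k+1}\prod_{h=1}^kn^{C\gamma}t^{1-i_h}\le n^{C'\gamma k}t^{-1},
\]
with $C'=C'(m,\delta)$. For $k\le10\ell+12$ and small $\gamma$, this is at most $n^{-\chi/2}$. A union bound over these multigraphs and over $j$ proves the claim on subgraphs.

Finally, the in-degree of $u$ in $G[V_j]$ is a sum of independent indicators. Its mean is at most $n^{C\gamma}$, by \eqref{qr} and \eqref{rsum} with $i=1$. Chernoff's bound completes the proof.
\end{proof}

\begin{proposition}[Correctness and running time]\label{prop-noerror}
Fix $\ell$ and $\eta>0$. If $\gamma$ is sufficiently small, then \whp\ the algorithm produces only correct pairs and runs in time $O(n^{1+\eta})$.
\end{proposition}

\begin{proof}
We use induction on the stage, starting from Proposition \ref{prop-core}. Suppose that all earlier pairs are correct, and that Stage $j$ matches $x$ to $x'$. The two spiders then have the same feet. Their union is a connected subgraph of $G[V_j]$ with at most $10\ell+12$ vertices. By Lemma \ref{lem-sparse}, it becomes a tree after the removal of at most one edge. This edge lies in at most one leg of each spider. So there are three feet whose legs are intact in both spiders. In a tree, the three paths joining three given vertices in pairs have exactly one common vertex. That vertex is $x$, and it is also $x'$. Hence $x=x'$.

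By the degree bound in Lemma \ref{lem-sparse}, $A_j$ and $B_j$ each contain at most $n^{1+5(\ell+1)C\gamma}$ spiders. We list those whose feet are already matched, and sort them by their feet to find the new pairs. Stage $0$ only requires sorting the degrees. There are $O(\log n)$ stages, so the bound on the running time holds for small $\gamma$.
\end{proof}

\subsection{Connecting each layer to the previous one}\label{sec-step}

Fix $1\le j\le J$, and write $t=t_j$ and $Q=Q_j$. In this section, $c$ and $C$ denote positive constants that depend only on $m,\delta,p,K$ and $M$. It is essential that they do not depend on $\ell$. The constants in $O(\cdot)$ may depend on the lengths of the paths.

For a sequence $z_0,\dots,z_k$, with repetitions allowed, put
\[
W(z_0,\dots,z_k)=(mp)^k\Big(1-\frac1m\Big)^{\#\{0<i<k:\ z_i>z_{i-1}\vee z_{i+1}\}}\prod_{i=1}^kq(z_{i-1},z_i),
\]
with the convention $q(z,z)=1/t$. For a path, this is the expected number of its copies in $H$, given $\psi$. When two sequences are concatenated, the value of $W$ is the product of their values times a factor in $[1/2,1]$. For $z\in Q$ and $k\ge0$, define
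\[
g_k(z)=\sum_{z_1,\dots,z_k\in Q}W(z,z_1,\dots,z_k),\qquad g_k=\frac1{|Q|}\sum_{z\in Q}g_k(z).
\]

\begin{lemma}[Growth inside a layer]\label{lem-layer}
There are a constant $\Lambda>1$ and an event $\mathcal E$, which depends only on $\psi$ and occurs \whp, on which the following hold. All layers satisfy $|Q_j|\ge t_j/4$. For all $1\le j\le J$,
\begin{equation}\label{qbounds}
c/t\le q(u,z)\le C/t\qquad\text{for }u,z\in Q_{j-1}\cup Q_j,
\end{equation}
and, for all $k,l\ge0$ and $z\in Q$,
\begin{equation}\label{g}
cg_k\le g_k(z)\le Cg_k,\qquad cg_kg_l\le g_{k+l}\le Cg_kg_l,\qquad g_k\ge c\Lambda^k .
\end{equation}
\end{lemma}

\begin{proof}
We include the event of Lemma \ref{lem-weights}(i) in $\mathcal E$; it implies \eqref{qbounds}. The bound on $|Q_j|$ follows from \eqref{M} with $i=0$ and Hoeffding's inequality.

Splitting off the first step gives $cg_k\le g_{k+1}(z)\le Cg_k$ for every $z\in Q$. Thus $g_{k+1}$ and $g_k$ are comparable, and the first claim in \eqref{g} follows. Splitting after $k$ steps gives the second. Let $c_*$ be the constant in its lower bound. If $c_*g_k\ge2$ for one fixed $k$, then $c_*g_{ik}\ge2^i$ for all $i\ge1$, and the third claim follows.

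It remains to find such a $k$. By Lemma \ref{lem-weights}(i), $g_k\ge(1-o(1))Y/t$ for fixed $k$, where
\[
Y=p^k\sum_{\Gamma\subset(t/K,t]}\ \prod_{u\in\Gamma}\Big(\xi_u^{\ind(u)}1_{\{1/M\le\xi_u\le M\}}(m)_{\outd(u)}\Big)\prod_{i=1}^k\frac{\kappa(z_{i-1},z_i)}\lambda
\]
and the sum is over the paths $\Gamma=(z_0,\dots,z_k)$. By independence, \eqref{M} and \eqref{riemann},
\[
\EE[Y]\ge\big(\vartheta(p\vartheta)^kI_k(1/K)-o(1)\big)t .
\]
By \eqref{K}, we can fix $k$ such that $\EE[Y]\ge5t/c_*$ for large $t$. Changing one of the independent variables $\xi_u$ changes $Y$ by $O(1)$. By McDiarmid's inequality, $Y\ge\EE[Y]/2$ except with probability exponentially small in $t$. Since $t\ge n^\chi$, this holds \whp\ for all $j$ at once.
\end{proof}

For $S\subseteq Q_{j-1}$, let $\mathcal C_j(S)$ be the set of centres of the spiders in $H$ that have their feet in $S$ and all other vertices in $Q_j$. Given $\psi$, this set depends only on the targets and marks of the slots of $Q_j$.

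\begin{proposition}[One layer identifies the next]\label{prop-step}
There are $\eps\in(0,1/4]$ and $\ell\ge1$ such that, uniformly over $\psi$ in $\mathcal E$, over $1\le j\le J$, and over $S\subseteq Q_{j-1}$ with $|S|\ge\eps t_{j-1}$,
\[
\PP\big(|\mathcal C_j(S)|<\eps t_j\mid\psi\big)=O(1/t_j).
\]
\end{proposition}

\begin{proof}
All expectations are conditional on $\psi$. Let $Z_x$ count the spiders in the definition of $\mathcal C_j(S)$ that have centre $x$, with ordered legs and with multiplicities. Put $N_1=\sum_xZ_x$ and $N_2=\sum_xZ_x^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\mathcal C_j(S)|\ge N_1^2/N_2 .
\end{equation}
Write $\sigma=|S|/t$ and $\Theta=\sigma g_\ell$, and assume for now that $\Theta\ge1$. By \eqref{qbounds} and \eqref{g}, the sequences that start at a given vertex of $Q$, make $k$ steps in $Q$ and then one step to $S$ have total $W$-value between $c\sigma g_k$ and $C\sigma g_k$.

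We also use the following consequence of \eqref{qbounds}. A fixed multigraph with $v$ vertices and $e$ edges has $O(t^{v-e})$ expected copies in $Q_{j-1}\cup Q_j$. This is $O(t)$ when it is connected, and $O(1)$ when in addition it contains a cycle.

\emph{The mean of $N_1$.} For a lower bound, take the centre in the older half of $Q$, and the first vertex after the centre on each leg in the younger half. The centre then uses none of its own slots. So the expected number of copies of a spider is the product of the $W$-values of its legs. By \eqref{g}, the sum over each leg is at least $c\Theta$. The choices in which two vertices coincide contribute $O(1)$ to the total. Hence, for large $n$,
\begin{equation}\label{N1}
\EE[N_1]\ge ct\Theta^5 .
\end{equation}

\emph{The mean of $N_2$.} We sum over pairs of spiders with a common centre. The pairs whose union contains a cycle contribute $O(1)$. Suppose that the union is a tree. Then each leg of the second spider follows a leg of the first for $i\in\{0,\dots,\ell+1\}$ steps, and afterwards avoids the first spider. The expected number of copies of an edge-disjoint union of paths is at most the product of their $W$-values, because $(m)_{i+i'}\le(m)_i(m)_{i'}$. The first spider therefore contributes at most $Ct\Theta^5$. By \eqref{g}, each leg of the second contributes a factor of at most
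\[
C\Big(1+\sigma\sum_{i=0}^\ell g_{\ell-i}\Big)\le C\Big(1+\Theta\sum_{i\ge0}\frac1{g_i}\Big)\le C\Theta .
\]
Thus, for large $n$,
\begin{equation}\label{N2}
\EE[N_2]\le Ct\Theta^{10}.
\end{equation}

\emph{Concentration.} Both $N_1$ and $N_2$ are sums of indicators. Each indicator states that a bounded number of given slots lie in $H$ and have given targets, and these edges form a connected graph. Two indicators are independent unless they share a slot, in which case their union is connected. Hence both variances are $O(t)$. Since $\EE[N_2]\ge\EE[N_1]\ge ct$, Chebyshev's inequality gives $N_1\ge\EE[N_1]/2$ and $N_2\le2\EE[N_2]$ with probability $1-O(1/t)$.

On this event, \eqref{CS}--\eqref{N2} give $|\mathcal C_j(S)|\ge c't$, where $c'>0$ depends on neither $\ell$ nor $S$. Set $\eps=\min\{c',1/4\}$. Then $\sigma\ge\eps/K$. As $g_\ell\ge c\Lambda^\ell$, we can finally choose $\ell$ so large that $\Theta\ge1$, as assumed.
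\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-above}]
Take $\eps$ and $\ell$ from Proposition \ref{prop-step}, and $\gamma$ from Proposition \ref{prop-noerror}. Define $S_0=Q_0$ and $S_j=\mathcal C_j(S_{j-1})$. Given $\psi$, the set $S_{j-1}$ is determined by the slots of vertices in $[1,t_{j-1}]$, so it is independent of the slots of $Q_j$. On $\mathcal E$ we have $|S_0|\ge\eps t_0$. Since $\sum_j1/t_j=O(n^{-\chi})$, Proposition \ref{prop-step} shows that, \whp,
\begin{equation}\label{Sj}
|S_j|\ge\eps t_j\qquad\text{for all }0\le j\le J .
\end{equation}
By Proposition \ref{prop-core}, the vertices of $S_0$ are matched in Stage $0$. By \eqref{inside}, the spiders that define $S_j$ lie in both $A_j$ and $B_j$. By induction, all vertices of $S_j$ are matched to themselves by the end of Stage $j$. The output therefore contains at least $|S_J|\ge\eps n$ pairs. Proposition \ref{prop-noerror} gives the remaining claims.
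\end{proof}

\section{The size of the overlap: Proof of Theorem \ref{thm-size}}\label{sec-size}

By local convergence, $\lim_L\lim_n\EE[N_{>L}]/n=\zeta_1$. Part (i) thus follows from Proposition \ref{prop-sym}.

For part (ii), take $\eta<1$, fix a large integer $k$, and add one stage to the algorithm.

\begin{description}
\item[Final stage.] Consider all pairs consisting of a path in $A$ and a path in $B$ of the same length, at most $2k+4$, that use only vertices of degree at most $\log n$. If their first vertices are already matched to each other, and so are their last vertices, propose to match the two paths vertex by vertex. Every unmatched vertex of $A$ accepts one of its proposals, if it has any.
\end{description}

There are at most $n(\log n)^{O(1)}$ such paths, and the stage can again be carried out by sorting. Call $x$ \emph{regular} if its ball of radius $4k+8$ in $G$ is a tree in which all vertices have degree at most $\log n$ in $G$. By local convergence, the expected number of vertices that are not regular is $o(n)$. If the earlier pairs are correct and $x$ is regular, then two paths that make a proposal for $x$ lie in this ball and have the same ends. So they coincide, and the proposal is correct. Hence the expected number of incorrect pairs is $o(n)$.

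To show that many vertices are matched, we use connectors as in \cite[Section 3.2]{DHH}. Let $n'=\lceil(1-\eta/2)n\rceil\ge t_{J-1}$. Call $x$ \emph{central} if it is the midpoint of a path of length $2k$ in $H[[n']]$, the part of $H$ present at time $n'$. By local convergence of $G_{n'}$, the expected number of central vertices is at least $(\zeta_2-o(1))n'$. For each central $x$, select such a path by a rule that depends only on $H[[n']]$. Let $U_1$ and $U_2$ be the sets of $k$ vertices on the two sides of $x$. A vertex $z>n'$ is a \emph{connector} for $U_i$ if its first two slots both lie in $H$, the first points to $U_i$, and the second points to $S_{J-1}$.

\begin{lemma}[Connecting long paths to the matched set]\label{lem-conn}
There is a $c>0$, independent of $k$, such that the expected number of central vertices for which $U_1$ or $U_2$ has no connector is at most $2e^{-c\eta k}n+o(n)$.
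\end{lemma}

\begin{proof}
Let $R_i$ count the vertices $z>n'$ whose first slot lies in $H$ and points to $U_i$. In the growth rule, every vertex has weight at least $\alpha$, and the total weight is at most $\lambda n$. Given the marked graph at time $n'$, the variable $R_i$ therefore dominates a binomial variable with parameters $n-n'$ and $pk\alpha/(\lambda n)$.

Next, condition on $\psi$, and on the targets and marks of all slots except the second slots of the vertices $z>n'$. This determines $U_i$, $R_i$ and $S_{J-1}$. Suppose that $\mathcal E$ holds and that $|S_{J-1}|\ge\eps t_{J-1}$, which is the case \whp\ by \eqref{Sj}. By Lemma \ref{lem-weights}(i), each remaining slot then lies in $H$ and points to $S_{J-1}$ with probability at least some $c_0>0$, independently of the others. Outside this exceptional event, $U_i$ has no connector with conditional probability at most $(1-c_0)^{R_i}$. By the binomial bound, the mean of this quantity is at most $e^{-c\eta k}$. Sum over $x$ and $i$.
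\end{proof}

Let $x$ be central and regular, and suppose that both $U_1$ and $U_2$ have a connector. Then $H$ contains a non-backtracking walk through $x$, of length at most $2k+4$, with both ends in $S_{J-1}$. As $x$ is regular, this walk is a path whose vertices have degree at most $\log n$. Since \whp\ all of $S_{J-1}$ is matched and no earlier pair is incorrect, $x$ ends up correctly matched. We conclude that
\[
\liminf_{n\to\infty}\EE[\ov]/n\ge(1-\eta/2)\zeta_2-2e^{-c\eta k},
\]
which is at least $\zeta_2-\eta$ for large $k$. This proves Theorem \ref{thm-size}. \qed

\appendix
\section{Appendix}

\subsection{The growth of path weights: Proof of Lemma \ref{lem-growth}}\label{app-growth}

Put
\[
c_0=\frac{m\alpha}\lambda,\qquad c_1=\frac{\sqrt{m(m-1)\alpha(\alpha+1)}}\lambda,\qquad \rho=\frac12-a=\frac\delta{2\lambda}.
\]
For $\delta>0$, \eqref{nu} states that $\nu=(c_0+c_1)/\rho$. In \eqref{w}, an interior vertex contributes $m\alpha$ if the path passes it monotonically, $m(m-1)$ if it is a local maximum, and $\alpha(\alpha+1)$ if it is a local minimum. Maxima and minima alternate. Substitute $z_i=e^{x_i}$, and note that $\kappa(e^x,e^{x'})=e^{-(x+x')/2-\rho|x-x'|}$. Writing $T$ for the number of changes of direction, we obtain
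\begin{equation}\label{Ik}
I_k(\epsilon)\asymp\int_{(\log\epsilon,0]^{k+1}}e^{(x_0+x_k)/2}\,c_0^{\,k-1-T}c_1^{\,T}\prod_{i=1}^ke^{-\rho|x_i-x_{i-1}|}\,dx ,
\end{equation}
with constants that depend on neither $k$ nor $\epsilon$.

Suppose that $\rho>0$. Let $(X_i)$ be a walk on the real line whose step lengths are independent and exponential with rate $\rho$. Its first direction is uniform, and each later step reverses the previous direction with probability $c_1/(c_0+c_1)$. Then \eqref{Ik} becomes
\begin{equation}\label{walk}
I_k(\epsilon)\asymp\Big(\frac{c_0+c_1}\rho\Big)^k\int_{\log\epsilon}^0e^{x/2}\,\EE_x\big[e^{X_k/2};\ X_1,\dots,X_k\in(\log\epsilon,0]\big]\,dx .
\end{equation}

\emph{Part (i).} Given the directions, $X_k-X_0$ is a difference of two independent sums of exponential variables. One of the sums has at least $k/2$ terms. So $X_k$ has a density bounded by $C/\sqrt k$, and (i) follows from \eqref{walk}.

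\emph{Part (ii).} If $\delta\le0$, we replace $\rho$ in \eqref{Ik} by a small positive number, which decreases the integrand. In all cases we may thus use \eqref{walk} as a lower bound, with $\tilde\nu=(c_0+c_1)/\rho>\nu'$. Let $\theta=(c_0\wedge c_1)/(c_0+c_1)$, and choose $h$ such that $\tilde\nu^h\theta/2>(\nu')^h$.

Whatever the past, the law of the next $h$ steps is at least $2\theta$ times the law of the first $h$ steps, which is symmetric. Their sum therefore has a prescribed sign with probability at least $\theta$. Choose $R$ such that the total length of $h$ steps is at least $R$ with probability at most $\theta/2$. Then, with conditional probability at least $\theta/2$, a block of $h$ steps has total length less than $R$ and a net displacement directed towards the point $-2R$. If the walk starts within distance $R$ of $-2R$ and this happens in $i$ consecutive blocks, then it stays in $(-4R,0)$ throughout. Hence $I_{hi}(e^{-4R})\ge c(\tilde\nu^h\theta/2)^i$, with $c>0$ independent of $i$. This proves (ii). \qed

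\subsection{Weights and degrees: Proof of Lemma \ref{lem-weights}}\label{app-weights}

For $z\ge2$, the density of $\psi_z$ at $x\le1/2$ is at most $Cz^\alpha x^{\alpha-1}$. This gives $\PP(\xi_z\le x)\le Cx^\alpha$. Also $\EE[\psi_z^i]\le\alpha^{(i)}(\alpha+\beta_z)^{-i}$, and $\alpha+\beta_z\ge cz$. So the $\xi_z$ have a uniformly bounded exponential moment, and \whp\ they are all at most $\log^2n$.

The variables $\log(1-\psi_i)$, $i\ge2$, are independent, with mean $-(1-a)/i+O(i^{-2})$ and variance $O(i^{-2})$. By Kolmogorov's maximal inequality, \whp,
\[
\big|\log\Pi_u-(1-a)\log(u/n)\big|\le
\begin{cases}\log\log n&\text{for all }u\in[n],\\ (\log n)^{-1/4}&\text{for }u\ge\log n.\end{cases}
\]
Since $q(u,z)=\xi_u\Pi_u/(\lambda u\,\Pi_{z-1})$, part (i) follows.

Given $\psi$, the degree $D_v^A$ is a sum of independent indicators with mean $s_A\mu_v$. Bernstein's inequality and a union bound give the first claim in (ii). For $v\le n/2$ we have $\sum_{z>v}\kappa(v,z)\asymp(n/v)^a$, so (i) gives $1+\mu_v=n^{o(1)}(1+y_v)$. For $v>n/2$, both $1+\mu_v$ and $1+y_v$ are $n^{o(1)}$. Finally, if $\mu_v\ge\log^3n$, then $D_v^A=(1+o(1))s_A\mu_v$. Otherwise, both $1+D_v^A$ and $1+\mu_v$ are $n^{o(1)}$. The same argument applies to $B$. \qed

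\end{document}
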